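\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\DeclareMathOperator{\cp}{CP}
\DeclareMathOperator{\tr}{tr}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\TT{\mathbb T_n^d}
\def\C{\mathcal C}
\def\G{\mathcal G}
\def\EE{\mathcal E}
\def\eps{\epsilon}
\def\one{\mathbf 1}
\newcommand\heading[1]{\medskip\noindent{\bf #1.}}

\title{Winding and rigidity of 3-colorings of the discrete torus\\ in every dimension $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A proper $3$-coloring of the even torus $(\Z/n\Z)^d$ is locally the reduction modulo $3$ of a height function, and this function may gain a non-zero vector $m$ around the torus. We prove that in every dimension $d\ge2$ a uniformly chosen coloring gains $m$ with probability at most $\exp(-c|m|^2n^{d-2})$. For $d\ge3$, a global height function therefore exists except with probability $\exp(-cn^{d-2})$. We deduce that the colors are split unevenly between the two sublattices, uniformly in $n$. Feldheim and Peled obtained results of both kinds for sufficiently large $d$, and suggested that analogues hold from dimension three on.

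The proof uses no Peierls argument. We cut the torus along its layers and glue it back with orthogonal matrices, an operation that cannot increase the partition function. Swapping clusters between the two halves of the torus shows that it does increase the weight of sloped colorings.
\end{abstract}

\section{Introduction}
Let $f$ be a uniformly random proper coloring of $\TT=(\Z/n\Z)^d$ with colors in $\Z_3$, where $n\ge4$ is even. For adjacent $v,w$, let $\nabla f(v,w)\in\{-1,1\}$ be congruent to $f(w)-f(v)$ modulo $3$. The sum of $\nabla f$ around a plaquette is a multiple of $6$ of absolute value at most $4$, so it vanishes. Hence all closed lines in direction $e_i$ carry the same sum $m_i(f)$. The vector $m(f)$ is the \emph{slope} of $f$. Our main theorem gives the slope Gaussian tails in every dimension. Throughout, $c$ and $C$ are positive constants that depend only on $d$.

\begin{theorem}\label{thm:slope}
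Let $d\ge2$. For every even $n\ge4$, every $1\le i\le d$ and every integer $m$,
\[
\P\big(m_i(f)=m\big)\le\exp\big(-c\,m^2n^{d-2}\big).
\]
\end{theorem}

We apply it to the distribution of the colors. Let $V^0,V^1$ be the bipartition classes, and let $\cp_{i,k}(f)$ be the fraction of $V^i$ that has color $k$. Each of these fractions has mean $1/3$.

\begin{theorem}\label{thm:rigid}
Let $d\ge3$. For every even $n\ge4$ and every color $k$,
\[
\E\Big(\min_{i\in\{0,1\}}\cp_{i,k}(f)\Big)\le\frac13-c.
\]
\end{theorem}

\subsection{Relation with height functions}
A \emph{height function} is an integer-valued function that changes by $\pm1$ along each edge. Summing $\nabla f$ gives a height function $h$ on $\Z^d$ with $h\equiv f\pmod 3$ and $h(v+ne_i)=h(v)+m_i(f)$. It descends to the torus exactly when $m(f)=0$. Summing the bound of Theorem~\ref{thm:slope} over $i$ and $m\ne0$, and noting that $\P(m(f)=0)>0$ for each $n$, we obtain the following.

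\begin{cor}\label{cor:lift}
For $d\ge3$, the probability that $f$ is not the reduction modulo $3$ of a height function on $\TT$ is at most $\exp(-cn^{d-2})$.
\end{cor}

We also need to know that $h$ is flat. When $m(f)=0$, let $\bar h$ be the average of $h$ over $\TT$, and let $h_R(x)$ be its average over $x+\{0,\dots,R-1\}^d$.

\begin{propos}\label{prop:flat}
For $d\ge3$ and $1\le R\le n$,
\[
\E\Big[n^{-d}\sum_{x}(h_R(x)-\bar h)^2\,;\ m(f)=0\Big]\le CR^{-1/3}.
\]
\end{propos}

\subsection{Remarks and extensions}
For $d\ge d_0$, with $d_0$ large and unspecified, Feldheim and Peled \cite{FP} bound the probability of a slope $m$ by $\exp(-c\|m\|_\infty n^{d-1})$, and the expectation in Theorem~\ref{thm:rigid} by $\exp(-c_0d/\log^2d)$ with $c_0$ absolute. Our results remove the hypothesis on the dimension. They do not improve these rates when $d$ is large. In particular, we do not reach the exponent $n^{d-1}$, which we expect to be correct in Corollary~\ref{cor:lift} for all $d\ge3$; see Section~\ref{sec:open}.

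Theorem~\ref{thm:slope} has the right order for attainable slopes proportional to $n$, since each coloring has probability at least $3^{-n^d}$. In thermodynamic terms, it says that the surface tension grows at least quadratically away from slope zero.

\subsection{Background and related works}
Long-range order for $3$-colorings in high dimensions is due to Peled \cite{P} and to Galvin, Kahn, Randall and Sorkin \cite{GKRS}. The torus was treated by Galvin and Randall \cite{GR} and in \cite{FP}. Later work covers low temperatures \cite{FS}, more colors \cite{PS}, and tori of fixed side length as $d\to\infty$ \cite{JK}. All of it requires large $d$. For $d=2$ the heights have logarithmic variance \cite{DHLRR}, and the dependence of the free energy on the slope is accessible by the Bethe ansatz \cite{DKKMT}. Adhikari, Gheissari and Peled \cite{AGP} recently analyzed sloped integer height functions in $d\ge3$ under a low-temperature assumption. The present model has no such small parameter.

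Our proof borrows several ideas. Bounding a twisted partition function by the untwisted one is the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS}. The usual argument reflects through edges, which is not possible here because the edge weight is not positive definite. Section~\ref{sec:IR} uses a second-order form of the idea, and a related inequality appears in Han's work on Villain-type models \cite{Han}. Cluster swapping is taken from Sheffield \cite{Sh}; see also \cite{CP}. Mi\l o\'s and Peled \cite{MP} used the chessboard estimate to control extreme gradients. Flipping Kempe chains underlies the algorithm of Wang, Swendsen and Koteck\'y \cite{WSK}.

\subsection{Proof of Theorem~\ref{thm:rigid}}
We deduce the theorem from Corollary~\ref{cor:lift} and Proposition~\ref{prop:flat}. Put $\Delta_k=\cp_{0,k}-\cp_{1,k}$. The expectation in the theorem equals $\frac13-\frac12\E|\Delta_k|$, and $|\Delta_k|\le1$. So it suffices to bound $\E\Delta_k^2$ from below. This quantity is positive for each $n$, and we may take $n$ large.

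A \emph{chain} is a connected component $K$ of $\{f\ne0\}$. Write $\theta_K=|K|/n^d$. Given $\{f=0\}$, each chain independently takes one of its two colorings by $1$ and $2$. We call passing to the other one a \emph{flip}. Since $\Delta_1-\Delta_2=2\sum_K\pm\theta_K$ with independent signs, the symmetry of the colors gives
\begin{equation}\label{eq:kempe}
\E\Delta_k^2\ge\tfrac14\E(\Delta_1-\Delta_2)^2=\E\sum_K\theta_K^2 .
\end{equation}

Every edge meets exactly one chain. Let $\omega_K$ equal $\nabla f$ on the edges meeting $K$, and $0$ elsewhere. Flipping $K$ negates $\omega_K$ and changes no other gradient. Thus $\omega_K$ sums to zero around plaquettes and has a slope, and $m(f)$ is the sum of these slopes with independent signs. Let $\Omega$ be the event that they all vanish. It is determined by $\{f=0\}$, and $\P(\Omega^c)\le2\P(m(f)\ne0)\to0$.

On $\Omega$, write $\omega_K$ as the gradient of a function $g_K$ on $\TT$. As $K$ is connected, we may normalize $g_K$ to equal $f\in\{1,2\}$ on $K$. Then $g_K$ is constant on each component of $\TT\setminus K$, with value $0$ or $3$. A flip replaces $g_K$ by $3-g_K$, and we may take $h=\sum_Kg_K$.

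Let $\bar g_K$ be the average of $g_K$, and let $b_K=\min(\bar g_K,3-\bar g_K)$. Rotating the colors shows that $\E[e^{2\pi i\bar h/3};m(f)=0]=0$. On $\Omega$, the conditional mean of $e^{2\pi i\bar h/3}$ given $\{f=0\}$ is $\prod_K\cos(2\pi b_K/3)\ge1-3\sum_Kb_K^2$. For large $n$ it follows that
\begin{equation}\label{eq:b}
\E\Big[\sum_Kb_K^2\,;\Omega\Big]\ge\tfrac13\big(1-2\P(\Omega^c)\big)\ge\tfrac14 .
\end{equation}

Let $G_K(x)$ be the average of $g_K$ over $x+\{0,\dots,R-1\}^d$, and let $v_K=n^{-d}\sum_x(G_K(x)-\bar g_K)^2$. A flip negates $G_K-\bar g_K$, so Proposition~\ref{prop:flat} gives $\E[\sum_Kv_K;\Omega]\le CR^{-1/3}$. Moreover $G_K(x)\in\{0,3\}$ unless the cube at $x$ meets $K$. Hence
\[
\tfrac32b_K\le\bar g_K(3-\bar g_K)=v_K+n^{-d}\sum_xG_K(x)(3-G_K(x))\le v_K+\tfrac94R^d\theta_K .
\]
Since $v_K\le9/4$, this yields $b_K^2\le5v_K+8R^{2d}\theta_K^2$. Taking $R$ to be a large constant in \eqref{eq:b} gives $\E\sum_K\theta_K^2\ge c$, and \eqref{eq:kempe} completes the proof.\qed

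\section{Preliminaries and Overview}
From now on $n$ exceeds a constant depending on $d$. Smaller $n$ are covered by adjusting the constants, because $\P(m_i=m)\le1/2$ for $m\ne0$.

\subsection{Preliminary definitions}
Vertices are written $(j,y)$ with $j\in\Z/n\Z$ and $y\in\mathbb T_n^{d-1}$. Those with a given $j$ form \emph{layer} $j$. Balls are taken in the sup-norm, and segments are parallel to an axis. A segment is \emph{monotone} if all its edges have the same gradient. The number of proper colorings of $\TT$ is $Z$.

\heading{Cut colorings}
Split each layer into a left and a right copy. A \emph{cut coloring} is a pair $\xi=(\xi^-,\xi^+)$ of maps $\TT\to\Z_3$, each proper within every layer, such that $\xi^+(v)\ne\xi^-(v+e_1)$ for all $v$. Gradients are defined inside each copy, and from the right copy of a layer to the left copy of the next. Proper colorings are the cut colorings with $\xi^-=\xi^+$.

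For $\eta,\eta':\mathbb T_n^{d-1}\to\Z_3$, let $T(\eta,\eta')$ be $1$ if both are proper and they differ everywhere, and $0$ otherwise. The matrix $T$ is symmetric, and $Z=\tr T^n$.

\heading{Shapes}
Let $\eta$ be a proper coloring of a layer, with height function $H$ on $\Z^{d-1}$. Its \emph{shape} at $y$ is
\[
S=\{z\in\Z^{d-1}:H(y+z)=H(y)-|z|_1\},
\]
and the \emph{radius} of the shape is $\ell(S)=\sup_{z\in S}|z|_1$. The set $S$ contains every geodesic from $0$ to one of its points. So $S$ is connected, and it contains a monotone segment from $0$ of length at least $\ell(S)/d$.

Every edge leaving $y+S$ ascends. Hence $H+2\cdot\one_{y+S}$ is again a height function. If $\ell(S)\le n/10$, then $\eta+2\cdot\one_{y+S}$ is a proper coloring of the layer, and the same segment is monotone in it. Whether the shape at $y$ equals $S$ depends only on the ball of radius $\ell(S)+1$ about $y$.

\heading{Defects}
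A \emph{defect} is a triple $a=(v,S,\eps)$, consisting of a base $v=(j,y)$, a shape with $\ell(S)\le n/10$, and a sign $\eps=\eps_a$. We attach to it a $0$--$1$ matrix $\tau_a$ indexed by $\Z_3^{\TT}$. For $\eps=+$, set $\tau_a(\xi^-,\xi^+)=1$ if
\begin{itemize}
\item layer $j$ of $\xi^-$ is proper on the ball of radius $\ell(S)+1$ about $y$, and has shape $S$ at $y$;
\item $\xi^+$ is obtained from $\xi^-$ by adding $2$ on $\{j\}\times(y+S)$.
\end{itemize}
For $\eps=-$ take the transpose. Thus $\tau_a$ is a partial permutation matrix, and it acts only on the coordinates in that ball of layer $j$. A cut coloring \emph{has defects} $a_1,\dots,a_k$ if $(\tau_{a_1}\cdots\tau_{a_k})(\xi^-,\xi^+)=1$.

\heading{Folding}
Let $\xi$ have at most two defects, lying in disjoint balls of layer $0$. Define two proper colorings of $\{0,\dots,n/2\}\times\mathbb T_n^{d-1}$ by
\[
f^{r}(i,z)=\xi^+(i,z),\qquad f^{l}(i,z)=\xi^-(-i,z).
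\]
Choose their height functions $h^r,h^l$ so that $D=h^r-h^l$ equals $2\eps$ on the set $y+S$ of each defect, and $0$ on the rest of layer $0$. The two functions have the same transverse slopes, so $D$ is periodic in $z$.

The function $D$ is even, changes by at most $2$ along edges, and is constant on layer $n/2$. We call this constant $m_1(\xi)$. It is the sum of the gradients along any closed line in direction $e_1$ that avoids the defects. A \emph{cluster} is a connected component of $\{D\ne0\}$. The sign of $D$ is constant on a cluster, and the set $y+S$ of a defect lies in a single cluster.

\begin{lemma}\label{lem:swap}
Exchanging $f^r$ and $f^l$ on a cluster $\C$ gives a cut coloring. This \emph{swap} negates $D$ on $\C$, reverses the signs of the defects in $\C$, and preserves $\min(h^r,h^l)$ and $\max(h^r,h^l)$.
\end{lemma}
\begin{proof}
On the outer boundary of $\C$ we have $h^r=h^l$, so the exchange produces two height functions. The colorings still agree on layer $n/2$. On layer $0$, the lower of the two functions is unchanged.
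\end{proof}

\begin{lemma}\label{lem:create}
Let a proper coloring have shape $S$ at $(0,y)$, with $\ell(S)\le n/10$, and suppose $D(1,y)=2\eps$. Add $2$ on $y+S$ in the right copy of layer $0$ if $\eps=+$, and in the left copy if $\eps=-$. The result is a cut coloring with defect $((0,y),S,\eps)$, in which $y+S$ lies in the cluster of $(1,y)$. The function $D$ is unchanged off $\{0\}\times(y+S)$.
\end{lemma}
\begin{proof}
Say $\eps=+$. Then $h^r(1,y)=h^r(0,y)+1$. For $z\in S$ we get
\[
h^r(1,y+z)\ge h^r(1,y)-|z|_1=h^r(0,y+z)+1 .
\]
So every edge from $\{0\}\times(y+S)$ to layer $1$ ascends, and it descends after the addition.
\end{proof}

\subsection{Proof overview}
A sum $W=\sum_a\eps_a\tau_a$ containing both signs of each defect is antisymmetric, so $e^{uW}$ is orthogonal. By H\"older's inequality, inserting such matrices between the copies of the layers cannot increase the partition function. To first order in $u$, the insertion counts defects with their signs. Among colorings of slope $m>0$, swaps cancel all defects except those in the cluster of layer $n/2$. These are positive, and their density is at least about $m/n$. Heuristically, the weight of slope $m$ is thus multiplied by $\exp((um/n-Cu^2)n^d)$, and $u\approx m/n$ gives Theorem~\ref{thm:slope}.

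The difficulty is that $e^{uW}$ has negative entries, and that a defect need not be removable within a bounded distance. In Section~\ref{sec:flux} we repair defects and replace $e^{uW}$ by a positive function of proper colorings. The error terms contain long monotone segments, which Section~\ref{sec:weights} shows to be rare.

\section{Weights on Cut Colorings}\label{sec:weights}
A \emph{weight} on a box $B$ is a real matrix $\Phi$ indexed by $\Z_3^B$. For weights on disjoint boxes, define
\[
\Big\langle\prod_B\Phi_B\Big\rangle=\frac1Z\sum_\xi\prod_B\Phi_B(\xi^-|_B,\xi^+|_B),
\]
the sum being over cut colorings with $\xi^-=\xi^+$ off the boxes. Functions of proper colorings are regarded as diagonal weights, and for them the bracket is the expectation. Weights that agree on all cut colorings are identified.

A unit cube between layers $j$ and $j+1$ is colored by $\xi^+$ on layer $j$ and by $\xi^-$ on layer $j+1$. It is \emph{$i$-steep} if all its edges in direction $e_i$ have the same gradient. Write $\xi_j^\pm$ for the restrictions to layer $j$ of $B$. A weight is \emph{elementary of order $k$} if it has the form
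\[
\prod_jO_j(\xi_j^-,\xi_j^+)\prod_jF_j(\xi_j^+,\xi_{j+1}^-),
\]
where each matrix $O_j$ has operator norm at most $1$, each $F_j$ takes values in $[0,1]$, and the following holds. There are $k$ distinct unit cubes of $B$, each with a prescribed direction, such that $F_j$ vanishes unless those between layers $j$ and $j+1$ are steep in their directions. Any product of matrices $\tau_a$ is elementary of order $0$. Let
\[
\|\Phi\|_*=\inf\sum_\alpha|c_\alpha|(3/4)^{k_\alpha},
\]
over all representations $\Phi=\sum_\alpha c_\alpha\Phi_\alpha$, with $\sum_\alpha|c_\alpha|<\infty$ and $\Phi_\alpha$ elementary of order $k_\alpha$.

\begin{lemma}\label{lem:holder}
For weights on disjoint boxes, $|\langle\prod_B\Phi_B\rangle|\le\prod_B\|\Phi_B\|_*$.
\end{lemma}
\begin{proof}
Given the colors on two antipodal layers, the two halves of the torus are independent and, after reflection, identically distributed. So $\P$ is reflection positive through planes of sites. The chessboard estimate (\cite{FILS}, \cite[Theorem~5.8]{B}) then states that for distinct unit cubes $Q$ with prescribed directions $i(Q)$,
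\[
\P\big(\text{each $Q$ is $i(Q)$-steep}\big)\le\prod_Q\P\big(\text{all unit cubes are $i(Q)$-steep}\big)^{1/n^d}.
\]
If all cubes are $1$-steep, the coloring is determined by one layer and $n$ signs. There are at most $3\cdot2^{n^{d-1}+n}$ such colorings, while $Z\ge2^{n^d/2}$. So each factor on the right is at most $3/4$ for large $n$.

By multilinearity we may assume that the weights are elementary. Multiplying the factors from the different boxes, we can write the bracket as $Z^{-1}\tr\prod_jO_jT_j$. Here $\|O_j\|\le1$, and $0\le T_j\le T$ entrywise. Also $T_j$ vanishes unless $k_j$ prescribed cubes are steep, where $\sum_jk_j$ is the total order. The Schatten $n$-norm of $T_j$ satisfies
\[
\|T_j\|_n^n=\tr(T_jT_j^{\top})^{n/2}\le Z(3/4)^{nk_j},
\]
because the trace is at most the number of proper colorings in which all $nk_j$ translates of these cubes in direction $e_1$ are steep. H\"older's inequality gives $|\tr\prod_jO_jT_j|\le\prod_j\|T_j\|_n\le Z(3/4)^{\sum_jk_j}$.
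\end{proof}

\begin{lemma}\label{lem:steep}
Let $\sigma$ be a segment of length $\ell$, taken in a prescribed copy if it lies in a layer. Let $B$ contain all vertices within distance $\ell$ of $\sigma$. Suppose that $\Phi$ is elementary and is supported on cut colorings that have at most two defects and in which $\sigma$ is monotone. Then $\|\Phi\|_*\le Ce^{-c\ell^d}$.
\end{lemma}
\begin{proof}
Let $\delta>0$ be a small constant and $w=\lfloor\delta\ell\rfloor$. We may assume $w\ge1$. Consider a cut coloring in the support. Its gradients come from heights that jump by $\pm2$ across each defect. A path that is monotone in the first coordinate meets jumps of total size at most $4$. So the gradient sums along $\sigma$ and along a parallel segment at $\ell_1$-distance $\rho$ differ by at most $2\rho+16$.

Take a tube with $\sigma$ along one of its edges, made of $w^{d-1}$ rows of $\ell$ unit cubes. Each of the $2^{d-1}$ segments bounding a row has at most $dw+8$ edges whose gradient disagrees with that of $\sigma$. Hence all but a fraction $\delta'=2^{d-1}(d+8)\delta$ of the $q=\ell w^{d-1}$ cubes are steep in the direction of $\sigma$.

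Split $\Phi$ according to the exact set of steep cubes in the tube. Each piece is elementary, so
\[
\|\Phi\|_*\le\sum_{i\le\delta'q}\binom qi(3/4)^{q-i}\le(9/10)^q
\]
if $\delta$ is small enough.
\end{proof}

\section{The Flux}\label{sec:flux}
\subsection{Repairing a defect}
Let a cut coloring have the defect $a=((j,y),S,\eps)$. For $z\in y+S$, the \emph{run} $k_z$ is the number of consecutive edges of gradient $\eps$ met when walking from $(j,z)$ in direction $e_1$. A \emph{marked defect} is a pair $\gamma=(a,(k_z))$. Its \emph{size} is $|\gamma|=\max(\ell(S),\max_zk_z)$, which we take to be at most $n/10$. Its \emph{ball} is the ball of radius $|\gamma|+1$ about its base. The number of marked defects with a given base, a given sign and size at most $r$ is at most
\begin{equation}\label{eq:nu}
\nu(r):=(r+2)^{(2r+1)^{d-1}}=e^{o(r^d)}.
\end{equation}
The same bound applies to shapes of radius at most $r$.

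To \emph{repair} $\gamma$, subtract $2\eps$ from the right copy of $(j,z)$ and from both copies of $(j+i,z)$, for all $z\in y+S$ and $1\le i\le k_z$.

\begin{lemma}\label{lem:repair}
If no other defect meets the ball of $\gamma$, the repair gives a cut coloring with $\xi^-=\xi^+$ on that ball. It is injective for fixed $\gamma$, and it changes nothing on or outside the boundary of the ball.
\end{lemma}
\begin{proof}
Take $j=0$ and $\eps=+$. Let $h$ be the height function on the right half of the ball. Let $H=h(0,\cdot)-2\cdot\one_{y+S}$, which is a height function for the left copy of layer $0$. We have $h(i,z)\le h(0,z)+i$, and for $z\in y+S$ equality holds exactly when $i\le k_z$. So the repair replaces $h(i,z)$ by $\min(h(i,z),H(z)+i)$. This is a minimum of two height functions of the same parity, hence a height function, and it equals $H$ on layer $0$. For $\eps=-$ use $\max(h(i,z),H(z)-i)$, where now $H=h(0,\cdot)+2\cdot\one_{y+S}$. The other assertions are immediate.
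\end{proof}

Let $\EE_\gamma$ be the set of proper colorings obtained by repairing a cut coloring whose only defect is $\gamma$. Membership is tested by undoing the repair. It is therefore a conjunction of conditions inside the ball of $\gamma$, each involving at most two consecutive layers. So $\one_{\EE_\gamma}$ is elementary, as is any product of such indicators. Both before and after the repair, a segment of length at least $|\gamma|/d$, determined by $\gamma$, is monotone.

Fix an integer $1\le L\le n/20$. The \emph{flux} at a vertex $v$ is the function of proper colorings
\[
J_v=\sum_{\gamma\text{ based at }v,\ |\gamma|\le L}\eps_\gamma\one_{\EE_\gamma}.
\]

\subsection{An exponential moment}
Place $N_L=\lfloor n/(10L)\rfloor^d$ disjoint cubes $B$ of side $10L$ in the torus. The \emph{core} of $B$ is a central cube of side $L$. Let $X_B$ be the sum of $J_v$ over the core. Then $|X_B|\le M:=2L^d\nu(L)$.

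\begin{propos}\label{prop:upper}
For $0\le u\le1/M$,
\[
\E\prod_B\big(1+uX_B+\tfrac12u^2X_B^2\big)\le\exp\Big(CN_L\big(u^2L^d+u^3M^3+ue^{-cL^d}\big)\Big).
\]
\end{propos}
\begin{proof}
Fix $B$. Let $W=\sum_a\eps_a\tau_a$, summed over the at most $M$ defects with base in the core and radius at most $L$. This is a sum of antisymmetric matrices, one acting on each layer of $B$. So $e^{uW}$ is a tensor product of orthogonal matrices, and $\|e^{uW}\|_*\le1$. Every product of $\tau_a$'s also has norm at most $1$. Removing the terms of degree three and higher from the exponential series gives
\begin{equation}\label{eq:taylor}
\big\|1+uW+\tfrac12u^2W^2\big\|_*\le1+u^3M^3.
\end{equation}

Write $\Phi\simeq\Psi$ if one may replace the other as the weight on $B$ in any bracket. Let $\tau_\gamma$ be $\tau_a$ restricted to the configurations with the runs specified by $\gamma$. When $\gamma,\gamma'$ have disjoint balls, define $\tau_{\gamma,\gamma'}$ from $\tau_a\tau_{a'}$ in the same way. Lemma~\ref{lem:repair} gives
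\begin{equation}\label{eq:match}
\tau_\gamma\simeq\one_{\EE_\gamma},\qquad\tau_{\gamma,\gamma'}\simeq\one_{\EE_\gamma}\one_{\EE_{\gamma'}}.
\end{equation}

\emph{First order.} Split each $\tau_a$ in $W$ according to its runs truncated at $L+1$. By \eqref{eq:match}, the pieces with all runs at most $L$ sum to a weight equivalent to $X_B$. There are at most $2L^d\nu(L+1)$ other pieces. Each is elementary and has a prescribed monotone segment of length $L+1$. By Lemma~\ref{lem:steep} and \eqref{eq:nu},
\begin{equation}\label{eq:first}
X_B\simeq W+R_1,\qquad\|R_1\|_*\le Ce^{-cL^d}.
\end{equation}

\emph{Second order.} Fix an ordered pair of bases in the core, at distance $\rho$, and let $r=\lfloor(\rho-3)/2\rfloor$. Marked defects of size at most $r$ with these bases have disjoint balls. By \eqref{eq:match}, they contribute equivalent terms to $X_B^2$ and to $W^2$. The remaining terms with these bases are of three kinds.
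\begin{enumerate}
\item Terms $\pm\one_{\EE_\gamma}\one_{\EE_{\gamma'}}$ of $X_B^2$ in which the larger size is some $\ell>r$.
\item Terms $\pm\tau_a\tau_{a'}$ of $W^2$ in which the larger radius is some $\ell>r$.
\item Pieces of $\pm\tau_a\tau_{a'}$ with both radii at most $r$, split according to the runs truncated at $\ell=r+1$, in which some run reaches $\ell$.
\end{enumerate}
For each $\ell\ge0$ there are at most $4\nu(\ell)^2$ terms of each kind. Each term is elementary, has at most two defects, and has a prescribed monotone segment of length at least $\ell/d$. (In the second kind, the segment of $a$ is monotone in the left copy of its layer, and that of $a'$ in the right copy of its layer. This holds even if the defects overlap.) By Lemma~\ref{lem:steep} and \eqref{eq:nu}, their total norm is at most
\[
\sum_{\ell\ge\max(r+1,0)}C\nu(\ell)^2e^{-c\ell^d}\le Ce^{-c\rho^d}.
\]
Summing over pairs of bases,
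\begin{equation}\label{eq:second}
X_B^2\simeq W^2+R_2,\qquad\|R_2\|_*\le CL^d.
\end{equation}

By \eqref{eq:taylor}, \eqref{eq:first} and \eqref{eq:second}, the factor $1+uX_B+\frac12u^2X_B^2$ is equivalent to a weight of norm at most $1+C(u^2L^d+u^3M^3+ue^{-cL^d})$. Make this replacement in every box and apply Lemma~\ref{lem:holder}.
\end{proof}

\subsection{The flux of a sloped coloring}
Let $m>0$ be an attainable value of $m_1$. Let $\P_m$ be $\P$ conditioned on $m_1(f)=m$, and let $Z_m$ be the number of such colorings. The measure $\P_m$ is translation invariant. Let $\mathrm{Bad}$ be the event that some segment of length $\lceil L/d\rceil$, starting within distance $L$ of $v$, is monotone.

\begin{propos}\label{prop:lower}
$\E_mJ_v\ge m/n-2\nu(L)\,\P_m(\mathrm{Bad})$.
\end{propos}
\begin{proof}
Take $v=(0,y)$ and fold the torus. When $m_1=m$, layer $n/2$ lies in a cluster $\G$ on which $D>0$. Swapping any other cluster preserves $m_1$.

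For a proper coloring, $D(1,y)\in\{0,\pm2\}$ is the sum of the gradients from $(-1,y)$ to $(1,y)$. Its mean under $\P_m$ is $2m/n$. Swaps cancel the contributions of clusters other than $\G$, so
\begin{equation}\label{eq:contact}
\P_m\big((1,y)\in\G\big)=m/n.
\end{equation}

Fix a shape $S$ with $\ell(S)\le L$. Let $A_S^\pm$ be the set of cut colorings with $m_1=m$, whose only defect is $(v,S,\pm)$, and whose runs are all at most $L$. Repairs preserve $m_1$, since they do not touch the lines outside $y+S$. Therefore
\begin{equation}\label{eq:count}
Z_m\E_mJ_v=\sum_S\big(|A_S^+|-|A_S^-|\big).
\end{equation}

The condition on the runs is not preserved by swaps, so we symmetrize it. Call a cut coloring with defect $(v,S,\pm)$ \emph{short} if, for every $z\in y+S$,
\begin{align*}
\max(h^r,h^l)(L+1,z)&<\max(h^r,h^l)(0,z)+L+1,\\
\min(h^r,h^l)(L+1,z)&>\min(h^r,h^l)(0,z)-L-1.
\end{align*}
Swaps preserve shortness. Shortness says that the function starting higher does not begin with $L+1$ ascents, and the one starting lower does not begin with $L+1$ descents. For $h^r$ this is the condition $k_z\le L$. Let $\hat A_S^\pm\subseteq A_S^\pm$ consist of the short elements.

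An element of $A_S^-\setminus\hat A_S^-$ has a monotone segment of length $L+1$ running left from layer $0$. The repair leaves this segment intact, so the repaired coloring lies in $\mathrm{Bad}$. Counting the possible marked defects,
\begin{equation}\label{eq:notshort}
\sum_S|A_S^-\setminus\hat A_S^-|\le\nu(L)Z_m\P_m(\mathrm{Bad}).
\end{equation}

A negative defect does not lie in $\G$. Swapping its cluster is thus a bijection from $\hat A_S^-$ onto the elements of $\hat A_S^+$ whose defect is not in $\G$. So $|\hat A_S^+|-|\hat A_S^-|$ counts the elements of $\hat A_S^+$ whose defect is in $\G$.

Now take a proper coloring with $m_1=m$ and $(1,y)\in\G$, outside $\mathrm{Bad}$. Its shape $S$ at $v$ has radius at most $L$. Lemma~\ref{lem:create} turns it into a cut coloring with a positive defect in $\G$. This cut coloring is short, because its runs are $0$ and its left half is unchanged. The map is injective, so \eqref{eq:contact} gives
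\[
\sum_S\big(|\hat A_S^+|-|\hat A_S^-|\big)\ge Z_m\big(m/n-\P_m(\mathrm{Bad})\big).
\]
Combining this with \eqref{eq:count} and \eqref{eq:notshort} proves the proposition.
\end{proof}

\section{Proof of the Slope Theorem}
We now prove Theorem~\ref{thm:slope}. By symmetry, take $i=1$ and an attainable $m$ with $0<m\le n$. Put $\kappa=-\log\P(m_1=m)$. For any positive function $G$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\E_m\log G\le\log\E_mG\le\kappa+\log\E G.
\end{equation}
Let $t_0>0$ be a small constant, and set
\[
t=\min(m/n,t_0),\qquad L=\big\lceil(\log(1/t))^{2/(2d-1)}\big\rceil.
\]
We have $L\le n/20$ for large $n$. The exponent $2/(2d-1)$ lies strictly between $1/d$ and $1/(d-1)$. Hence, as $t\to0$,
\begin{equation}\label{eq:scales}
M=t^{-o(1)},\qquad e^{-cL^d}=o(t^2).
\end{equation}
Since $t\ge t_0m/n$, it suffices to prove $\kappa\ge ct^2n^d$. We may assume $\kappa\le t^2n^d$.

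We first bound $\P_m(\mathrm{Bad})$. Fix a direction, and place a segment of length $\lceil L/d\rceil$ in that direction at the center of each box. Let $I_B$ indicate that it is monotone. By Lemmas~\ref{lem:holder} and~\ref{lem:steep},
\[
\E\prod_B(1+I_B)\le(1+Ce^{-cL^d})^{N_L}.
\]
Use \eqref{eq:jensen}, translation invariance and $N_L\ge cn^d/L^d$. They show that each such segment is monotone with $\P_m$-probability at most $CL^dt^2$. So $\P_m(\mathrm{Bad})\le CL^{2d}t^2$. By Proposition~\ref{prop:lower} and \eqref{eq:scales}, we get $\E_mJ_v\ge t/2$ if $t_0$ is small.

Next apply \eqref{eq:jensen} to the product in Proposition~\ref{prop:upper}. Its factors are positive, and $\log(1+x+x^2/2)\ge x-|x|^3$ for $|x|\le1$. For $0\le u\le1/M$ we obtain
\[
\kappa\ge N_L\Big(\tfrac12utL^d-C_1\big(u^2L^d+u^3M^3+ue^{-cL^d}\big)\Big),
\]
where $C_1\ge1$ depends only on $d$, and not on $t_0$. Take $u=t/(8C_1)$. If $t_0$ is small, then \eqref{eq:scales} gives $u\le1/M$, and it shows that the last two error terms together contribute at most $\frac18utL^d$. Therefore $\kappa\ge\frac14N_LL^dut\ge ct^2n^d$.\qed

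\section{Fluctuations of the Height Function}\label{sec:IR}
This section proves Proposition~\ref{prop:flat}. Fold a uniformly random proper coloring. For a cluster $\C$, let $\beta(\C)$ be the number of its vertices in layer $1$.

\begin{lemma}\label{lem:contacts}
$\E\sum_\C\beta(\C)^2\le Cn^{d-1}$.
\end{lemma}
\begin{proof}
Fix a shape $S$ of radius $\ell\le n/10$. Let $\beta_S(\C)$ count the vertices $(1,y)\in\C$ for which the shape at $(0,y)$ is $S$. Let $p(y,y')$ be the probability that $(1,y)$ and $(1,y')$ are counted for the same cluster. Put
\[
W_y=\tau_{((0,y),S,+)}-\tau_{((0,y),S,-)},\qquad W=\sum_yW_y,
\]
viewed as matrices acting on layer $0$. The matrix $W$ is antisymmetric and $T^n$ is positive semidefinite, so
\begin{equation}\label{eq:neg}
\sum_{y,y'}\langle W_yW_{y'}\rangle=Z^{-1}\tr(W^2T^n)\le0.
\end{equation}

Suppose $|y-y'|_\infty>2\ell+2$. Then $Z\langle W_yW_{y'}\rangle$ counts the cut colorings with a defect of shape $S$ at each of the two points, weighted by the product of the signs. When the defects lie in different clusters, swapping the first cluster reverses this product. When they lie in the same cluster, the product is $1$. Applying Lemma~\ref{lem:create} at both points maps the colorings counted by $p(y,y')$ injectively to cut colorings of the second type. Hence $p(y,y')\le\langle W_yW_{y'}\rangle$.

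For the remaining pairs, Lemmas~\ref{lem:holder} and~\ref{lem:steep} bound both $p(y,y')$ and $|\langle W_yW_{y'}\rangle|$ by $Ce^{-c\ell^d}$. There are at most $n^{d-1}(4\ell+5)^{d-1}$ such pairs. So \eqref{eq:neg} gives
\[
\E\sum_\C\beta_S(\C)^2=\sum_{y,y'}p(y,y')\le Cn^{d-1}e^{-c\ell^d}.
\]
By the same two lemmas, layer $0$ has a shape of radius greater than $n/10$ with probability at most $Ce^{-cn^d}$, and this event contributes at most $C$. On its complement $\beta=\sum_S\beta_S$. Minkowski's inequality now applies, because $\sum_\ell\nu(\ell)e^{-c\ell^d/2}<\infty$.
\end{proof}

Let $\psi(v)=\nabla f(v-e_1,v)+\nabla f(v,v+e_1)$. For a function $g$ on $\TT$ and $q\in\frac{2\pi}n\Z^d\cap(-\pi,\pi]^d$, write $\hat g(q)=\sum_ve^{iq\cdot v}g(v)$.

\begin{lemma}\label{lem:IR}
$\E|\hat\psi(q)|^2\le Cn^d$ for every $q$.
\end{lemma}
\begin{proof}
Write $q=(q_1,q')$ and $Y_j=\sum_ye^{iq'\cdot y}\psi(j,y)$. We have $\psi(0,y)=D(1,y)$. By Lemma~\ref{lem:swap}, the clusters have independent uniform signs given $|D|$. So Lemma~\ref{lem:contacts} gives
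\[
\E|Y_0|^2\le4\,\E\sum_\C\beta(\C)^2\le Cn^{d-1}.
\]

Put $\Gamma_j=\E\,Y_0\overline{Y_{2j}}$. For $1\le j<n/2$, the reflection through layers $j$ and $j+n/2$ maps $Y_0$ to $-Y_{2j}$, and these two variables depend on opposite halves of the torus. By reflection positivity, $\Gamma_j\le0$. On the other hand,
\[
\sum_{j=0}^{n/2-1}\Gamma_j=\frac2n\,\E\Big|\sum_{j=0}^{n/2-1}Y_{2j}\Big|^2\ge0 .
\]
Hence $\sum_j|\Gamma_j|\le2\Gamma_0$, and so $\E|\sum_je^{2ijq_1}Y_{2j}|^2\le n\Gamma_0\le Cn^d$. The odd layers satisfy the same bound by translation invariance.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
When $m(f)=0$ we have $|\hat\psi(q)|=2|\sin q_1|\,|\hat h(q)|$. Applying Lemma~\ref{lem:IR} in each coordinate direction gives the infrared bound
\[
\E\big[|\hat h(q)|^2;\,m(f)=0\big]\le Cn^d|q|^{-2},\qquad0<|q|\le1.
\]
By Parseval's identity,
\[
n^{-d}\sum_x(h_R(x)-\bar h)^2=n^{-2d}\sum_{q\ne0}|\chi(q)|^2|\hat h(q)|^2,
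\]
where the Fourier multiplier of the block average satisfies $|\chi(q)|\le\min(1,C/(R|q|))$. Let $\delta=R^{-1/3}$. Since $d\ge3$, the terms with $|q|\le\delta$ contribute at most $C\delta^{d-2}\le C\delta$ in expectation. Since $h$ has gradients $\pm1$, we have $n^{-2d}\sum_q|q|^2|\hat h(q)|^2\le C$. So the other terms contribute at most $CR^{-2}\delta^{-4}\le C\delta$.
\end{proof}

\section{Remarks and Open Problems}\label{sec:open}
\begin{enumerate}
\item (Surface order) Does Corollary~\ref{cor:lift} hold with $n^{d-1}$ in place of $n^{d-2}$ for all $d\ge3$? It does for large $d$ \cite{FP}, and we could not prove it for $d=3$. Heuristically, the obstacle is a continuum of flat phases, one for each value of the mean height. A real-valued surface has such a continuum, and for it $n^{d-2}$ is the true order. Our argument does nothing to exclude this behavior.
\item (High probability) Theorem~\ref{thm:rigid} bounds an expectation. We expect the imbalance between the sublattices to be bounded below with probability tending to one. This would require ruling out cancellation between several chains of positive density.
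\item (Odd side length) Evenness of $n$ is used in the reflections and in Lemma~\ref{lem:holder}. Our results say nothing about odd tori, on which the slope never vanishes.
\end{enumerate}

\end{document}
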